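\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[Simple loops and topological type]{Simple loops and the topological type of surface group representations in $\PSL(2,\CC)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

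\begin{abstract}
The $\PSL(2,\CC)$-character variety of a closed surface has two components, distinguished by liftability to $\SL(2,\CC)$. We prove that every non-liftable representation is almost elliptic: along some sequence of embedded pairs of pants it converges to a representation with an elliptic or trivial boundary curve. In particular, a representation lifts as soon as the translation lengths of simple loops are bounded away from zero. No discreteness or properness is assumed. We also prove a sharp Milnor--Wood inequality, depending on the topological type, for the infimum of the Hitchin function over all complex structures.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$. For a complex reductive group $G$, the character variety $\cR_G$ of $S$ has one connected component $\cR_G(c)$ for each topological type $c$. This is due to J.~Li \cite{Li} when $G$ is connected and semisimple. Garc\'ia-Prada and Oliveira \cite{GO} proved it in general, by fixing a complex structure on $S$ and finding the local minima of the Hitchin function on the moduli space of Higgs bundles.

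Once the components are known, one wants to know what the topological type says about a single representation. For $\PSL(2,\RR)$ the extremal types are the Fuchsian ones \cite{Go88}, and Bowditch \cite{Bo} asked whether every other type forces some simple loop to be non-hyperbolic. This question governs the dynamics of the mapping class group \cite{MW,Lin,Wan}. For $G=\PSL(2,\CC)$ there are two types, and $w_2(\rho)\in\{0,1\}$ vanishes exactly when $\rho$ lifts to $\SL(2,\CC)$. Discrete faithful representations lift, by Culler's theorem \cite{Cu}. Bowditch's question cannot be carried over literally, because almost every representation of either type sends all simple loops to loxodromic elements. We prove that it has a positive answer in the limit.

Call $\rho$ \emph{almost elliptic} if its restrictions to some sequence of embedded pairs of pants converge, up to conjugation, to a representation in which a boundary curve is elliptic or trivial. The main result is the following (see Theorem \ref{thm:main}).

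\begin{theorem}\label{thm:intro1}
Every representation $\rho:\pi_1S\to\PSL(2,\CC)$ which does not lift to $\SL(2,\CC)$ is almost elliptic. In particular, it sends essential simple closed curves to elements of arbitrarily small translation length.
\end{theorem}

So Culler's theorem for surface groups needs neither discreteness nor faithfulness, only a condition on simple loops. Related results are discussed in Remark \ref{rmk:known}.

We use the Hitchin function too, but we fix the representation and vary the complex structure. Let $e(\rho)$ be the infimum of the energy of $\rho$-equivariant maps $\widetilde S\to\HH^3$, over all maps and all complex structures on $S$. For reductive $\rho$ this is, up to normalisation, the infimum of the Hitchin function along the isomonodromic deformation of $\rho$. It satisfies the following bounds (see Theorems \ref{thm:main} and \ref{thm:MW}).

\begin{theorem}\label{thm:intro2}
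Every representation satisfies $e(\rho)\leq2\pi\,(2g-2-w_2(\rho))$, and equality occurs in both components. If $\rho$ is not almost elliptic, then $e(\rho)\geq2\pi(g-1)$.
\end{theorem}

The infimum is in general not attained. It is attained by a branched minimal surface, possibly with nodes, whose holonomy is a limit of the mapping class group orbit of $\rho$. True branch points are excluded by a classical theorem. The difficulty lies in the false branch points, near which the map covers an embedded disc. They can be moved without changing the area, and for an indiscrete representation there need be no quotient surface to which one could pass. The central step of the paper removes them (see Theorem \ref{thm:immersion}).

\begin{theorem}
If $\rho$ is not almost elliptic, then $e(\rho)$ is the area of a minimal \emph{immersion}, defined on the complement of a multicurve, which is equivariant for a limit of the orbit of $\rho$.
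\end{theorem}

To prove this we minimise a second time. Among branched minimisers we choose one whose lattice of integral harmonic $1$-forms is lexicographically smallest. A cut-and-paste argument then shows that every harmonic $1$-form vanishes at the branch point, which is impossible.

Theorem \ref{thm:intro1} is in line with the expectation, going back to Goldman, that the mapping class group acts ergodically on the non-liftable component (see \cite{Go06,Can}). We do not prove that conjecture.

\section{Representations and topological invariants}

From now on $G=\PSL(2,\CC)$, the group of orientation-preserving isometries of $\HH^3$. A \emph{simple loop} is an essential simple closed curve in $S$. A \emph{multicurve} is a possibly empty union of disjoint, pairwise non-isotopic simple loops. The translation length $\ell(A)=\inf_xd(x,Ax)$ is a continuous function on $G$. We put
\[
s(\rho)=\inf\{\ell(\rho(\gamma)) : \gamma\text{ a simple loop}\}.
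\]

\begin{definition}
Let $P$ be a pair of pants. A representation $\rho:\pi_1S\to G$ is \emph{almost elliptic} if there are $\pi_1$-injective embeddings $\iota_n:P\to S$ such that suitable conjugates of $\iota_n^*\rho$ converge to a representation under which some boundary curve of $P$ fixes a point of $\HH^3$.
\end{definition}

\begin{proposition}\label{prop:examples}
Each of the following conditions implies that $\rho$ is not almost elliptic.
\begin{enumerate}
\item $s(\rho)>0$.
\item The closure of the set of values $\tr^2\rho(\gamma)$ on simple loops does not meet $[0,4)$, and $|\tr^2\rho(a)-4|+|\tr[\rho(a),\rho(b)]-2|$ has a positive lower bound over the standard generating pairs $(a,b)$ of $\pi_1$-injective embedded pairs of pants.
\item $\rho$ is discrete and faithful.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), use the continuity of $\ell$. In (2), the first condition excludes an elliptic limit and the second a trivial one. For (3), a limit of discrete faithful representations of a non-abelian free group is discrete and faithful \cite{Jo}, so no non-trivial element has a fixed point in $\HH^3$.
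\end{proof}

The invariant $w_2(\rho)$ is the second Stiefel--Whitney class of a reduction of the flat $G$-bundle to $\mathrm{SO}(3)$. It can be tested on subsurfaces.

\begin{lemma}\label{lem:gluelifts}
Let $C$ be a multicurve. Suppose that on each component of $S\setminus C$ the restriction of $\rho$ has a lift to $\SL(2,\CC)$ for which all peripheral traces have negative real part. Then $\rho$ lifts.
\end{lemma}

\begin{proof}
Over an annulus around a curve of $C$ the flat $G$-bundle has two lifts up to isomorphism, and their holonomies have opposite traces. The lifts given on the two sides are therefore isomorphic over the annulus, and can be glued.
\end{proof}

\section{Equivariant surfaces and their limits}

\subsection{Energy and area}

Let $W$ be an oriented surface, possibly disconnected. A \emph{representation on $W$} consists of one homomorphism $\pi_1W_i\to G$ for each component $W_i$. It may be conjugated independently on each component. An equivariant map $f$ is a section of the associated flat $\HH^3$-bundle. Given a complex structure on $W$, its energy satisfies
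\[
E(f)=\frac12\int_W|df|^2\ \geq\ \Area(f),
\]
with equality when $f$ is weakly conformal. We define $e(\rho)$ as the infimum of $E(f)$ over all complex structures on $S$ and all smooth $\rho$-equivariant maps. If $\rho$ is reductive and the complex structure is fixed, the least energy is a universal multiple of $\|\varphi\|^2_{L^2}$, where $\varphi$ is the Higgs field corresponding to $\rho$ \cite{Hi,Do,Co}.

Let $g_{\HH}$ be the metric of $\HH^3$. Suppose that $f$ is smooth and has finite energy for a metric $g_0$ of finite area. For the conformal structure of $g_\varepsilon=f^*g_{\HH}+\varepsilon g_0$ we have
\begin{equation}\label{eq:area}
E(f)\leq\Area(g_\varepsilon),\qquad\text{and}\qquad \lim_{\varepsilon\to0}\Area(g_\varepsilon)=\Area(f).
\end{equation}
Hence $e(\rho)$ is also the infimum of the areas of smooth equivariant maps. By smoothing, Lipschitz maps give the same infimum.

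\subsection{Limits of an orbit}

Fix $\rho$. For a multicurve $C$, let $Z_C$ be the set of representations on $S\setminus C$ which are limits of conjugates of $(\phi_n^*\rho)|_{S\setminus C}$, for orientation-preserving diffeomorphisms $\phi_n$ of $S$. The set $Z_C$ is closed. It is invariant under conjugation, and under orientation-preserving diffeomorphisms of $S\setminus C$ which fix each end, since these extend to $S$ after an isotopy. We refer to these operations as \emph{symmetries}.

\begin{definition}
A \emph{$C$-surface} is a triple $(\sigma,X,f)$, where $\sigma\in Z_C$, $X$ is a complex structure on $S\setminus C$ for which every end is a punctured disc, and $f$ is a $\sigma$-equivariant map of class $W^{1,2}_{\mathrm{loc}}$ with finite energy. Let $e_C\in[0,\infty]$ be the infimum of the energies of $C$-surfaces.
\end{definition}

We use the standard facts on such maps: the Poincar\'e inequality, Rellich compactness, lower semicontinuity of the energy, and regularity of minimisers (see \cite{KS}).

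Let $c$ be a loop around an end of a $C$-surface, and write the end as $\RR/\Z\times[0,\infty)$. Almost every horizontal circle contributes at least $\frac12\ell(\sigma(c))^2$ to the energy. Therefore
\begin{equation}\label{eq:peripheral}
\ell(\sigma(c))=0.
\end{equation}

\begin{proposition}\label{prop:compact}
Let $(\sigma_n,X_n,f_n)$ be $C$-surfaces whose energies converge to $E_\infty<\infty$. Then there are a multicurve $C'\supset C$ and a $C'$-surface of energy at most $E_\infty$. If the $X_n$ do not stay in a compact part of moduli space, one can take $C'\neq C$.
\end{proposition}

\begin{proof}
Pass to a subsequence and apply symmetries. By Deligne--Mumford compactness \cite{Hu}, there is a multicurve $C'\supset C$ such that $X_n$ converges smoothly on compact subsets of $S\setminus C'$ to a complex structure $X$ whose ends are punctured discs. If the subsequence diverges in moduli space, then $C'\neq C$.

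Let $W$ be a component of $S\setminus C'$ and fix $o\in\HH^3$. By the Poincar\'e inequality we may conjugate so that $\int_Kd(f_n,o)^2$ is bounded for each compact $K\subset\widetilde W$. For $\gamma\in\pi_1W$, integrate
\[
d(o,\sigma_n(\gamma)o)\leq d(o,f_n(\gamma x))+d(f_n(x),o)
\]
over a disc. This shows that $\sigma_n(\gamma)$ is bounded. Thus, along a subsequence, $\sigma_n|_W\to\sigma$ and $f_n\to f$ in $L^2_{\mathrm{loc}}$, with $f$ equivariant for $\sigma$. Do this on every component. A diagonal argument gives $\sigma\in Z_{C'}$, and lower semicontinuity gives $E(f)\leq E_\infty$.
\end{proof}

\subsection{Ends of minimal surfaces}

In this subsection $W$ is a connected hyperbolic Riemann surface of finite type. The map $f$ is $\sigma$-equivariant, non-constant, harmonic, weakly conformal and of finite energy. Its branch points, the zeros of $df$, are isolated. Write $m_p-1$ for the order of vanishing of $df$ at $p$, and $A$ for the second fundamental form. If $f^*g_{\HH}=\lambda^2|d\zeta|^2$ in a conformal coordinate $\zeta=x+iy$, the Gauss equation reads
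\begin{equation}\label{eq:gauss}
\Delta\log\lambda=\Bigl(1+\tfrac12|A|^2\Bigr)\lambda^2+2\pi\sum_p(m_p-1)\delta_p.
\end{equation}

Identify $G$ with the bundle of oriented orthonormal frames of $\HH^3$. Away from the branch points, a tangent direction $v$ of $\widetilde W$ determines a frame $\Phi(v)\in G$, formed by the directions of $df(v)$ and $df(iv)$ and the unit normal. The map $\Phi$ is $\sigma$-equivariant.

Given an end, identify $\widetilde W$ with the upper half-plane so that a loop $c$ around this end acts by $\zeta\mapsto\zeta+1$. If there is no branch point at height $y$, lift the path $x\mapsto\Phi(\partial_x|_{x+iy})$ to a path $\widetilde\Phi$ in $\SL(2,\CC)$. Then
\[
\widehat\sigma(c)=\widetilde\Phi(1)\widetilde\Phi(0)^{-1}
\]
is a lift of $\sigma(c)$. It is locally constant in $y$.

\begin{lemma}\label{lem:ends}
The total branching order $b=\sum_p(m_p-1)$ is finite. Each end has an \emph{angle} $\beta\geq0$ such that $\tr\widehat\sigma(c)=2\cos(\beta/2)$ for large $y$, and
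\begin{equation}\label{eq:GB}
E(f)+\frac12\int_W|A|^2+2\pi b+\sum_{\mathrm{ends}}\beta=2\pi|\chi(W)|.
\end{equation}
Moreover, each end contains horizontal circles of arbitrarily large height and arbitrarily small induced length.
\end{lemma}

\begin{proof}
By \eqref{eq:gauss} the function $h(y)=\int_0^1\log\lambda\,dx$ is convex. By Jensen's inequality $\int_1^\infty e^{2h}dy\leq E(f)$. Hence $h'$ increases to a limit $-\beta\leq0$, which defines $\beta$. It follows that the right-hand side of \eqref{eq:gauss} has finite mass in the end, and so $b$ is finite. As the boundary of the region below it, the circle at height $y$ has total geodesic curvature $h'(y)$. The Gauss--Bonnet formula now gives \eqref{eq:GB}.

Since $\iint(1+|A|^2)\lambda^2<\infty$ in the end, there are heights $y_k\to\infty$ at which $\int_0^1(1+|A|)\lambda\,dx\to0$. This proves the last assertion.

Let $J$ generate the rotations about the third vector of the frame. Along a horizontal line
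\[
\widetilde\Phi^{-1}\widetilde\Phi'=\vartheta'J+R,\qquad \vartheta(x)=-\int_0^x\partial_y\log\lambda,\qquad |R|\leq\mathrm{const}\cdot(1+|A|)\lambda.
\]
Put $\Psi=\widetilde\Phi\exp(-\vartheta J)$. Then $\Psi^{-1}\Psi'$ is the conjugate of $R$ by an element of the compact group $\exp(\RR J)$. So $\Psi(0)^{-1}\Psi(1)\to I$ along the heights $y_k$, while $\vartheta(1)=-h'(y_k)\to\beta$. Thus $\widetilde\Phi(0)^{-1}\widetilde\Phi(1)\to\exp(\beta J)$, which has trace $2\cos(\beta/2)$.
\end{proof}

\subsection{Parabolic ends}

At a parabolic end we need an estimate which is uniform in the map. We use the model $\HH^3=\CC\times\RR_{>0}$.

\begin{lemma}\label{lem:cusp}
For each $M>0$ there are $a,y_0>0$ with the following property. Let $f=(w,t):\HH^2\to\HH^3$ be harmonic and weakly conformal, with $f(\zeta+1)=f(\zeta)+(1,0)$ and $t(i)\leq M$. Then $\lambda\geq a/y$ for $y\geq y_0$. In particular there is no branch point of height at least $y_0$, and a parabolic end has angle $0$.
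\end{lemma}

\begin{proof}
The induced metric has curvature at most $-1$, so $f$ is $1$-Lipschitz by the Ahlfors--Schwarz lemma. Interior estimates for harmonic maps then give a universal bound on $\nabla df$. Hence the stretch factor $y\lambda$ is $L$-Lipschitz on $\HH^2$ for a universal $L$.

With Euclidean operators, the harmonic map equation gives
\[
t\,\Delta t=|\nabla t|^2-|\nabla w|^2,
\]
and conformality gives $|\nabla t|\leq|\nabla w|$. So $t$ is superharmonic, and $\bar t(y)=\int_0^1t\,dx$ is positive and concave on $(0,\infty)$. Thus $\bar t(y)\leq y\,\bar t(1)$ for $y\geq1$. At such heights $\log t$ varies by at most $1$ along each horizontal line. Therefore $t\leq M'y$ for $y\geq1$, where $M'=\exp(2)M$. It follows that
\[
d(f(\zeta),f(\zeta+1))=2\arsinh\frac1{2t}\geq\frac{2a}y,\qquad a=\arsinh\frac1{2M'}.
\]
The horizontal segment from $\zeta$ to $\zeta+1$ has hyperbolic length $1/y$. So $y\lambda\geq2a$ at some point of it, and $y\lambda\geq2a-L/y$ on all of it. Take $y_0=\max(1,L/a)$. Finally, $h(y)\geq\log(a/y)$ forces $\beta=0$.
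\end{proof}

\section{The Hitchin function and its minima along an orbit}

\subsection{Existence of minima}

We have $e_\emptyset\leq e(\rho)$. Among all multicurves $C$ with $e_C\leq e(\rho)$, fix one with the largest number of components. A \emph{minimiser} is a $C$-surface of energy $e_C$.

\begin{proposition}\label{prop:minimisers}
Let $\rho$ be any representation.
\begin{enumerate}
\item Minimisers exist.
\item The map of a minimiser is smooth, harmonic and weakly conformal. No compactly supported modification of it has smaller area.
\item Up to symmetries, every sequence of minimisers has a subsequence converging to a minimiser. Here convergence means that, on each component, the Fuchsian representations of the $X_n$ converge, the $\sigma_n$ converge, and the maps $f_n:\HH^2\to\HH^3$ converge smoothly on compact sets.
\item $e_C=e(\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
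(1) Apply Proposition \ref{prop:compact} to a minimising sequence. Since $e_{C'}\leq e_C\leq e(\rho)$, the choice of $C$ gives $C'=C$.

(2) The map minimises energy for fixed $\sigma$ and $X$, so it is smooth and harmonic. Varying $X$ on compact sets shows that its Hopf differential vanishes. Now apply \eqref{eq:area} to a smooth compactly supported modification, with $g_0$ conformal for $X$. Outside a compact set $g_\varepsilon$ is conformal for $X$, so we obtain $C$-surfaces. Hence the modified map has area at least $e_C$. The same follows for Lipschitz modifications by smoothing.

(3) By Proposition \ref{prop:compact} and the choice of $C$, the $X_n$ stay in a compact part of moduli space. So we may assume that their Fuchsian representations converge. The maps $f_n$ are $1$-Lipschitz and harmonic. After conjugating so that $f_n(i)$ is a fixed point of $\HH^3$, both $f_n$ and $\sigma_n$ subconverge as stated. The limit is a $C$-surface of energy at most $e_C$.

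(4) Take a minimiser $(\sigma,X,f)$ and $\varepsilon>0$. By Lemma \ref{lem:ends} we can cut off the ends along circles of induced length less than $\varepsilon$; on components where $f$ is constant this is trivial. Call the remaining compact surface $W'$. Let $\phi_n^*\rho$ converge to $\sigma$ as in the definition of $Z_C$. Then there are $\phi_n^*\rho$-equivariant maps over $W'$ whose induced metrics converge uniformly to that of $f$.

Extend these maps over each annulus of $S\setminus W'$ by the geodesic homotopy between their two boundary values. A normal Jacobi field $Y$ on a geodesic of length $l$ in $\HH^3$ satisfies
\[
\int_0^l|Y|\leq\int_0^l\frac{\sinh(l-r)|Y(0)|+\sinh(r)|Y(l)|}{\sinh l}\,dr\leq|Y(0)|+|Y(l)|.
\]
So for large $n$ each annulus has area at most $2\varepsilon$, however far apart its boundary curves are. There are at most $3g-3$ annuli. By \eqref{eq:area}, $e(\rho)=e(\phi_n^*\rho)\leq e_C+6g\varepsilon$.
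\end{proof}

\subsection{Moving a branch point}

We use the theorem of Osserman and Gulliver that least area surfaces in dimension three have no true interior branch points (\cite{Os,Gu}; see also \cite{MiW}).

\begin{theorem}[Osserman, Gulliver]\label{thm:OG}
Let $f$ be a non-constant weakly conformal harmonic map from an open disc to a Riemannian $3$-manifold, whose area is not decreased by any compactly supported modification. Then every branch point is false. That is, there is a holomorphic coordinate $z$ centred at it with $f=F(z^m)$, where $m\geq2$ and $F$ is a conformal embedding.
\end{theorem}

Let $p$ be a branch point of a minimiser, on a component where $f$ is non-constant. Choose a coordinate disc $D$ around $p$ on which $f=F(z^m)$, and put $\omega=\exp(2\pi i/m)$. The following operation is Osserman's cut-and-paste.

Let $\alpha\subset D$ be a regular analytic arc starting at $0$, short enough that $|z|$ increases along it. Cut $D$ along $\alpha$ and $\omega\alpha$. Then glue the left side of each of these arcs to the right side of the other, matching $z\in\alpha$ with $\omega z$. Call the result $D'$. The function $z^m$ descends to $D'$ as a branched covering of degree $m$ onto a disc. The origin gives rise to two points of $D'$, with local degrees $1$ and $m-1$. The tips of the two arcs become one point $p'$, with local degree $2$. By the Riemann--Hurwitz formula $\chi(D')=1$, so $D'$ is a disc.

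Give $D'$ the complex structure for which this covering is holomorphic. Replace $D$ by $D'$, keeping the map $F(z^m)$. The representation and the energy are unchanged. So we obtain a new minimiser $(\sigma,X',f')$, which has a branch point at $p'$. We call this the \emph{surgery along $\alpha$}.

\begin{lemma}\label{lem:surgery}
Let $v$ be a harmonic function on a neighbourhood of $\overline D$ with $v(z)=v(\omega z)$ for $z\in\alpha$. Then $v$ defines a function $v'\in W^{1,2}(D')$ with the same Dirichlet integral. If $v'$ is harmonic, then $v(z)=v(\omega z)$ on all of $D$.
\end{lemma}

\begin{proof}
The function $v'$ is continuous, and piecewise smooth away from three points. The complements of the cuts in $D$ and $D'$ are conformally the same, which gives the first statement. Near an interior point of a seam, $z$ is a holomorphic coordinate on $D'$. There $v'$ equals $v(z)$ on one side and $v(\omega z)$ on the other. If $v'$ is harmonic, these two functions agree by analytic continuation.
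\end{proof}

\subsection{Description of the minima}

\begin{theorem}\label{thm:immersion}
Suppose that $\rho$ is not almost elliptic. Then every minimiser is an immersion, and all its ends are parabolic.
\end{theorem}

\begin{proof}
Every simple loop in $S\setminus C$, peripheral or not, is a boundary curve of a $\pi_1$-injective pair of pants in $S\setminus C$. So no $\sigma\in Z_C$ sends such a loop to an element fixing a point of $\HH^3$. Hence a minimiser is non-constant on each component, and its ends are parabolic by \eqref{eq:peripheral}.

Suppose that some minimiser has a branch point in a component $W$ of $S\setminus C$. Let $\cK$ be the set of pairs consisting of a minimiser and a branch point of it in $W$.

We claim that $\cK$ is sequentially compact up to symmetries. By Proposition \ref{prop:minimisers}(3), we need only show that along a convergent sequence of minimisers the branch points cannot escape into an end. Let $c$ be a loop around the end. The parabolic elements $\sigma_n(c)$ converge to a parabolic element. After conjugating by convergent sequences in the domain and the target, $c$ acts on both by the unit translation. Lemma \ref{lem:cusp} then applies with $M$ independent of $n$, which proves the claim.

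Let $k$ be the genus of $W$. We distinguish two cases.

\smallskip
\emph{Case $k\geq1$.} For an element of $\cK$, let $\overline X$ be the compact Riemann surface obtained by filling in the punctures of $X|_W$. For $u\in H^1(\overline X,\Z)$, let $\|u\|$ be the least $L^2$-norm of a closed $1$-form representing $u$. It is attained only by the harmonic form. Consider the vectors
\begin{equation}\label{eq:lex}
(\|u_1\|,\dots,\|u_{2k}\|),\qquad u_1,\dots,u_{2k}\in H^1(\overline X,\Z)\text{ linearly independent}.
\end{equation}
For fixed $\overline X$, the lexicographically smallest one is the vector of successive minima of the lattice. This depends continuously on $\overline X$ and is invariant under symmetries. By compactness, minimising one entry at a time, we can choose an element of $\cK$ and classes $u_i$ for which \eqref{eq:lex} is lexicographically smallest overall.

Let $p$ be the chosen branch point, with $D$ and $\omega$ as above. Write the harmonic representative of $u_i$ as $dv_i$ near $\overline D$. These representatives span the real harmonic $1$-forms of $\overline X$. Since $k\geq1$, some holomorphic $1$-form does not vanish at $p$. So $dv_i(p)\neq0$ for some $i$, and this $v_i$ is not invariant under $z\mapsto\omega z$. Let $j$ be the first index for which $v_j$ is not invariant.

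The function $v_j(z)-v_j(\omega z)$ is harmonic, vanishes at $0$, and is not identically zero. Its zero set therefore contains a regular analytic arc $\alpha$ starting at $0$. Perform the surgery along $\alpha$. This gives a new element of $\cK$. We identify the two cohomology groups through the complement of the disc, and write $\|\cdot\|'$ for the new norm.

Lemma \ref{lem:surgery} applies to $v_j$ by the choice of $\alpha$, and to $v_1,\dots,v_{j-1}$ because they are invariant. So for $i\leq j$ the class $u_i$ is represented on the new surface by a closed form of norm $\|u_i\|$. For $i=j$ this form is not harmonic. Therefore
\[
\|u_i\|'\leq\|u_i\|\quad(i<j),\qquad\|u_j\|'<\|u_j\|,
\]
contradicting the minimality of \eqref{eq:lex}.

\smallskip
\emph{Case $k=0$.} Since $b\geq1$ and the energy on $W$ is positive, \eqref{eq:GB} gives $|\chi(W)|\geq2$. So $W$ has at least four ends. Fix four of them and let $\kappa$ be their cross-ratio. Choose an element of $\cK$ at which $|\kappa|$ is maximal, and write $f=F(z^m)$ on a disc $D$ around its branch point $p$.

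For small $\varepsilon\in\CC$, remove a smaller concentric disc from $D$. Glue in a disc with coordinate $\xi$ along an annulus, by
\[
z=\xi\,(1+\varepsilon\xi^{-2})^{1/m}.
\]
The map $f$ extends over the new disc as $F(\xi^m+\varepsilon\xi^{m-2})$. It covers the same image $m$ times, so its energy is unchanged, and it still has a branch point. This gives a holomorphic family of Riemann surfaces, each underlying an element of $\cK$.

The Kodaira--Spencer class at $\varepsilon=0$ is represented by the vector field $(mz)^{-1}\partial_z$ on the annulus. The differential of $\kappa$ is a non-zero quadratic differential $q$ on the sphere, with simple poles at the four chosen punctures and no other poles. Such a differential has no zeros. Writing $q=q(z)dz^2$ on $D$, we see that $\kappa'(0)$ is a non-zero multiple of $\operatorname{Res}_{z=0}q(z)\,dz/z=q(0)\neq0$. This contradicts the maximality of $|\kappa|$.
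\end{proof}

\section{Simple loops and the topological type}

It remains to read off the topological type from a minimiser.

\begin{proposition}\label{prop:lift}
If some minimiser is an immersion and all its ends have angle less than $\pi$, then $\rho$ lifts to $\SL(2,\CC)$.
\end{proposition}

\begin{proof}
Let $(\sigma,X,f)$ be such a minimiser, and let $\phi_n^*\rho$ converge to $\sigma$. If $C=\emptyset$, the $\mathrm{SO}(3)$-reduction defined by $f$ is $f^*T\HH^3\cong TS\oplus\RR$. As $\chi(S)$ is even, $w_2(\sigma)=0$. Since $w_2$ is locally constant, $w_2(\rho)=w_2(\phi_n^*\rho)=0$.

Suppose now that $C\neq\emptyset$. Let $W$ be a component of $S\setminus C$, and let $c_1,\dots,c_r$ be horizontal circles high in its ends. The group $\pi_1W$ is free, so $\sigma|_W$ has a lift $\widetilde\sigma$. Pull back the double cover $\SL(2,\CC)\to G$ by the frame map $\Phi$, and divide by the action of $\pi_1W$ defined by $\widetilde\sigma$. The result is a double cover of the unit tangent bundle $T^1W$.

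Its monodromy along a fibre is $-1$, because a full rotation lifts to a path from $I$ to $-I$. Its monodromy along the velocity curve of $c_j$ is the sign $\epsilon_j$ for which $\widetilde\sigma(c_j)=\epsilon_j\widehat\sigma(c_j)$. By Lemma \ref{lem:ends} we have $\tr\widehat\sigma(c_j)>0$, so $\epsilon_j$ is the sign of $\tr\widetilde\sigma(c_j)$. By the Poincar\'e--Hopf theorem, the velocity curves add up to $\chi(W)$ times the fibre in $H_1(T^1W,\Z/2)$. Hence
\[
\epsilon_1\cdots\epsilon_r=(-1)^{\chi(W)}=(-1)^r.
\]
So the number of ends with positive trace is even, and there is a character $\pi_1W\to\{\pm1\}$ equal to $-1$ on exactly these ends. Multiplying $\widetilde\sigma$ by it makes all peripheral traces negative.

Since $\pi_1W$ is free, this lift is a limit of lifts of the approximating representations. For large $n$, Lemma \ref{lem:gluelifts} therefore applies to $\phi_n^*\rho$. Thus $\phi_n^*\rho$ lifts, and so does $\rho$.
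\end{proof}

\begin{theorem}\label{thm:main}
If $\rho:\pi_1S\to\PSL(2,\CC)$ is not almost elliptic, then $\rho$ lifts to $\SL(2,\CC)$ and $e(\rho)\geq2\pi(g-1)$. This applies in particular under each of the conditions of Proposition \ref{prop:examples}.
\end{theorem}

\begin{proof}
Take a minimiser. By Theorem \ref{thm:immersion} and Lemma \ref{lem:cusp}, it is an immersion and its ends have angle $0$. So $\rho$ lifts by Proposition \ref{prop:lift}.

The immersion is two-sided, and it is stable by Proposition \ref{prop:minimisers}(2). Thus $\int(|A|^2-2)\psi^2\leq\int|\nabla\psi|^2$ for compactly supported functions $\psi$. Punctures have zero capacity, so we may let $\psi\to1$ and obtain $\int|A|^2\leq2E(f)$. Summing \eqref{eq:GB} over the components gives $2\pi(2g-2)\leq2E(f)=2e(\rho)$.
\end{proof}

\begin{corollary}
Suppose that $\rho$ does not lift, or that $e(\rho)<2\pi(g-1)$. Then $s(\rho)=0$. If moreover $\rho$ takes values in a convex cocompact Kleinian group, then it sends some simple loop to an element of finite order.
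\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{thm:main}. In a convex cocompact group, the translation lengths of the elements of infinite order are bounded away from zero.
\end{proof}

\begin{theorem}\label{thm:MW}
Every representation satisfies $e(\rho)\leq2\pi(2g-2-w_2(\rho))$. Equality occurs for both values of $w_2$.
\end{theorem}

\begin{proof}
Take a minimiser. By Proposition \ref{prop:minimisers}(4),
\[
2\pi(2g-2)-e(\rho)=\sum_W\bigl(2\pi|\chi(W)|-E(f|_W)\bigr),
\]
where $W$ runs over the components of $S\setminus C$. A component on which $f$ is constant contributes at least $2\pi$. By \eqref{eq:GB}, any other component contributes at least $2\pi b+\sum\beta\geq0$. This proves the inequality when $w_2(\rho)=0$.

Suppose that $e(\rho)>2\pi(2g-3)$. Then there are no constant components and no branch points, and the angles add up to less than $2\pi$. Let $\beta,\beta'$ be the angles on the two sides of a curve $c$ of $C$. Both $4\cos^2(\beta/2)$ and $4\cos^2(\beta'/2)$ equal the limit of $\tr^2(\phi_n^*\rho)(c)$. So $\beta\equiv\pm\beta'$ modulo $2\pi$. Since $\beta+\beta'<2\pi$, we get $\beta=\beta'<\pi$. By Proposition \ref{prop:lift}, $w_2(\rho)=0$. This proves the inequality when $w_2(\rho)=1$.

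Finally, let $\rho$ take values in $\PSL(2,\RR)$ and have Euler number $d$, so that $w_2(\rho)\equiv d$ modulo $2$. Orthogonal projection onto the invariant plane does not increase area, so $e(\rho)\geq2\pi|d|$. The values $d=2g-2$ and $d=2g-3$ both occur \cite{Go88,Hi}, and they give equality.
\end{proof}

Theorems \ref{thm:intro1} and \ref{thm:intro2} follow. In our normalisation, the non-zero critical values of the Hitchin function on Higgs bundles of type $c$ are the numbers $2\pi d$ with $0<d\leq2g-2$ and $d\equiv c$ modulo $2$ \cite{Hi}. So Theorem \ref{thm:MW} says that the maximum of $e$ on $\cR_G(c)$ is the highest critical value.

\begin{remark}\label{rmk:known}\mbox{}
\begin{enumerate}
\item For discrete faithful representations the lifting statement is Culler's theorem \cite{Cu}. The sign of peripheral traces in that setting was studied by Calegari \cite{Cal}. For maps into $3$-manifolds, false branch points can be excluded with Gabai's simple loop theorem \cite{Ga}. The passage from stability to the bound $2\pi(g-1)$ is an argument of Uhlenbeck and Hass (see \cite{Ha}). The link between $w_2$ and the parity of the number of branch points is familiar from complex projective structures \cite{GKM}.

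\item The energy as a function on Teichm\"uller space was studied by Goldman and Wentworth \cite{GW}. Degenerating minimising sequences are used for $\PSL(2,\RR)$ by Deroin and Tholozan \cite{DT} and by Lin \cite{Lin}. An auxiliary equivariant real function also appears, in an area minimisation for discrete representations, in \cite{Dis}. For real representations, Bowditch's question was treated in genus two by March\'e and Wolff \cite{MW} and in Euler number zero by Lin \cite{Lin}. Wan \cite{Wan} proved that $s(\rho)=0$ almost everywhere, for every invariant Radon measure, when $g\geq3$ and the Euler number satisfies $0<|d|\leq g-1$. These results concern real representations, whereas Theorem \ref{thm:main} applies at every point of the complex character variety.

\item Bowditch's $Q$-conditions require that only finitely many simple loops have small trace. For type-preserving representations of the punctured torus they characterise the quasi-Fuchsian ones \cite{TZZ}. The hypothesis of Theorem \ref{thm:main} contains no such finiteness condition, and it does not make the energy proper. For instance, it holds for the fibre group of a hyperbolic mapping torus. We do not know whether a representation of a closed surface group which is not almost elliptic must be discrete and faithful.
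\end{enumerate}
\end{remark}

\end{document}
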